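\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newcommand{\st}[1]{\par\bigskip\noindent{\bf #1}\hspace{0.3cm}}
\newcommand{\pf}{\par\bigskip\noindent{\bf Proof}\par}
\newcommand{\sect}[1]{\par\vspace{0.7cm}\noindent{\bf #1}\par\medskip}
\newcommand{\id}{{\rm id}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\Int}{\operatorname{int}}

\title{Branched coverings of spheres by simply connected manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\noindent{\bf Abstract} We prove that a closed, simply connected PL
$n$-manifold which is parallelisable away from a point is a branched
covering of the $n$-sphere with $\lfloor n/2\rfloor+8$ sheets. Some products
of spheres need at least $\lfloor n/2\rfloor$ sheets, so the number required
for this class of manifolds is determined up to an additive constant. With no
condition on the tangent bundle, $n-2$ sheets are shown to suffice when
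$n\geq19$.

\sect{Introduction}

Alexander \cite{A} showed that every closed oriented PL $n$-manifold $M$ is a
branched covering of $S^n$. Let $\delta(M)$ be the least possible degree. It
is at most 3 when $n=3$ by \cite{Hi}, \cite{Hir}, \cite{M1} and at most 4 when
$n=4$ by \cite{P}. Berstein and Edmonds \cite{BE1} proved that $\delta(M)$ is
at least the rational cup length of $M$. The cup length of the torus is $n$
but that of a simply connected manifold is at most $n/2$, and the problem
arises whether such manifolds really need fewer sheets. In dimension four,
Blair, Cahn, Kjuchukova and Meier \cite{BCKM} ask whether three are enough
(with a condition on the branch set) and prove this when there are no
1-handles. In higher dimensions there are constructions for special
manifolds, such as products with spheres \cite{HM}, but Hughes, Kjuchukova
and Miller \cite{HKM} record as open even the existence of a bound depending
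only on $n$.

In this paper we show that $\delta(M)\leq\lfloor n/2\rfloor+8$ if $M$ is
simply connected and almost parallelisable, that is, parallelisable away from
a point. Apart from the constant 8 this is best possible. For an arbitrary
tangent bundle we obtain less: if $M$ is $q$-connected, $q\geq1$, then
$\delta(M)\leq\max(n-q-1,\lfloor n/2\rfloor+8)$. We do not prove a bound of
the form $n/2+O(1)$ for all simply connected manifolds, nor do we answer the
four-dimensional question.

In \S1 we fix terminology and recall constructions of Alexander and
Montesinos. \S2 shows how to remove a sheet from a covering, using a variant
of the colouring lemma of Hatcher and Wahl \cite{HW}. In \S3 this is combined
with a theorem of Edmonds \cite{E} to limit the branching in each codimension.
\S4 constructs coverings with a prescribed germ; their degree is still at least
the dimension. In \S5 we apply that construction in slices of small dimension
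to extend coverings over handles of index up to about $n/2$. The main theorems
are in \S6, where a covering is built over the successive skeleta of $S^n$ by
framed surgery on the sheets that avoid a spine of $M$.

\sect{\S 1 Positive maps}

Spaces and maps are piecewise linear, manifolds are compact and oriented, and
a set of negative dimension is empty. We refer to \cite{RS} for general
position, regular neighbourhoods and handles.

\st{Definition 1.1} A map $f:W\to X$ of $n$-manifolds is {\bf positive} if,
for some triangulations, it carries each $n$-simplex isomorphically onto an
$n$-simplex preserving orientation. It is a {\bf branched covering}, or
briefly a {\bf covering}, if also $f^{-1}(\partial X)=\partial W$. Two
coverings $W\to X$ of closed manifolds are {\bf concordant} if they are the
ends of a covering $W\times I\to X\times I$.

\medskip
Near an interior point $x$, a positive map is the cone on a covering
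$S^{n-1}\to S^{n-1}$, whose degree $r(x)$ is the {\bf local degree}. It is
constant on open simplices and equals 1 exactly where $f$ is a local
homeomorphism. The points with $r\geq2$ are the branch points and their image
is the branch set. The local degrees in an interior fibre of a covering add
up to its degree.

If $f$ restricts to a covering between two $n$-balls, we may replace this
restriction by any other covering between them with the same boundary values.
We call this a {\bf ball move}. By coning, a ball move on a closed manifold
does not change the concordance class.

\st{Lemma 1.2} {\it A map $h:W\to S^n$ which is positive near a compact set
$C\supset\partial W$ agrees near $C$ with a positive map.

If moreover $h$ has degree $d$ as a map to $D^n\subset S^n$, with
$h^{-1}(\partial D^n)=\partial W$, then for some $s\geq0$ it agrees near $C$
with a covering $W_s\to D^n$ of degree $d+s$. Here $W_s$ is $W$ with $s$ open
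balls removed, and each new boundary sphere is mapped homeomorphically.}

\pf
This is Alexander's construction. By general position we may take $h$ to be
simplicial and non-degenerate. On each of the $s$ simplices $\sigma$ whose
orientation is reversed, replace $h$ by a homeomorphism onto the ball
$S^n\setminus\Int h(\sigma)$ with the same boundary values. The result is
positive. In the second case take $W_s$ to be the inverse image of $D^n$.

\st{Example 1.3} Let $j,k\geq1$ and $j+k=m+1$, and let $\iota$ be the
involution of $D^j\times D^k$ that changes the sign of one coordinate in each
factor. The quotients by $\iota$ of $D^j\times D^k$, $S^{j-1}\times D^k$ and
$D^j\times S^{k-1}$ are balls. Given a covering $f:Y\to X$ of $m$-manifolds,
call an embedding $S^{j-1}\times D^k\to\Int Y$ {\bf symmetric} if on it $f$ is
the quotient map onto a ball $\beta\subset X$.

If a $j$-handle is attached to $Y\times I$ by a symmetric embedding, then $f$
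extends to a covering of $X\times I$. Indeed the quotient of
$(S^{j-1}\times D^k\times I)\cup(D^j\times D^k)$ can be identified with
$\beta\times I$ relative to the bottom and sides, and elsewhere we use
$f\times\id$. This device is due to Montesinos; see \cite{M2} and \cite{E}.

\st{Remark 1.4} We shall use generic fibres in the following form. Let
$\Delta,E$ be discs and let $Z\to\Delta\times E$ be a map of a compact
polyhedron with finitely many marked subpolyhedra. Triangulate this map and the
projection to $E$ simultaneously. Near any interior point $t$ of a top simplex
of $E$, after a fibre-preserving change of coordinates, the map and the marked
subpolyhedra are the products of their fibres over $t$ with a disc. If $Z$ is
the part of a closed manifold lying over $\Delta\times E$, then after
shrinking $\Delta$ slightly the fibre is a manifold whose boundary is the part
over $\partial\Delta$.

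\st{Lemma 1.5} {\it Let $f$ map a finite complex to an affine space, linearly
on the derived subdivision. Let $\zeta_1,\ldots,\zeta_\ell$ be distinct open
simplices that are mapped into an affine subspace $\Lambda$, and let
$Z\subset\Lambda$ be a polyhedron. If the images of their barycentres are moved
generically in $\Lambda$, then}
$$\dim\bigl(Z\cap f\zeta_1\cap\ldots\cap f\zeta_\ell\bigr)\leq
\dim Z-\sum_i(\dim\Lambda-\dim\zeta_i).$$

\pf
A point $x_i\in\zeta_i$ has a positive coordinate at the barycentre of
$\zeta_i$, and zero coordinate at that of any simplex which is not a face of
$\zeta_i$. So the points $f(x_i)$ depend on the images of the $\ell$
barycentres through an invertible triangular matrix. For fixed $x_i$ and $z$,
the equations $f(x_i)=z$ therefore impose $\ell\dim\Lambda$ independent
conditions. Now let $x_i\in\zeta_i$ and $z\in Z$ vary and count dimensions.

\st{Remark 1.6} Let $f$ be positive and simplicial for a triangulation $T$,
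and let $K$ be a polyhedron in its domain. Subdivide so that $K$ is a
subcomplex, and move each barycentre of $K$ slightly and generically within
the open simplex of $T$ that contains it. This is realised by an isotopy
preserving the simplices of $T$. Lemma 1.5 then applies to the simplices of
$K$ over any open simplex $\tau$ of the original triangulation of the target,
with $\Lambda$ the span of $\tau$. We say that $K$ has been made
{\bf generic}.

\sect{\S 2 Removing a sheet}

In this section $X$ is $S^n$ or $D^n$, $n\geq2$, the map $f:W\to X$ is a
covering and $A\subset W$ is a polyhedron. When $X=D^n$ we suppose given a
component $\Sigma$ of $\partial W$ which misses $A$ and is mapped
homeomorphically. Triangulate so that $f$ is simplicial, $A$ is a subcomplex
and $\partial X$ is full. A simplex not contained in $\partial W$ is {\bf free}
if it is not in $A$ and $r=1$ on its interior. We assume that
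\begin{equation}
\mbox{every $k$-simplex not in $\partial X$ has at least $k+1$ free lifts.}
\tag{$*$}
\end{equation}

\st{Lemma 2.1} {\it After subdividing $X$, and $W$ correspondingly, one can
choose for every vertex $v$ a lift $\tilde v\notin A$ at which $f$ is a local
homeomorphism, so that $\tilde v\in\Sigma$ when $v\in\partial X$, and no two
chosen lifts are adjacent unless both lie in $\Sigma$.}

\pf
We proceed over the simplices $\tau\not\subset\partial X$ in order of
dimension $k$, the case $k=0$ being clear. Each lift already chosen over
$\partial\tau$ lies in exactly one lift of $\tau$. This lift is free and we
call it the colour of the vertex. We must subdivide $\tau$ and colour the new
vertices so that no interior edge has ends of the same colour.

Number $k+1$ of the free lifts $1,\ldots,k+1$, so that the one meeting
$\Sigma$, if any, is not among $1,\ldots,k$. Then for $i\leq k$ no two
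vertices of $\partial\tau$ of colour $i$ are adjacent. Begin with the cone on
$\partial\tau$ and give its apex colour 1. For $i=1,\ldots,k$ in turn, bisect
every edge with both ends of colour $i$ and give the midpoints colour $i+1$.

Inductively, the interior vertices of colour $i$ are not adjacent to one
another. So a simplex contains at most one of the edges to be bisected, and
the new vertices are again not adjacent. Also inductively, an interior vertex
of colour $i$ is interior to the cone on a simplex of $\partial\tau$ with
colours $1,\ldots,i-1$. A remaining interior edge with ends of the same colour
would join an interior vertex of colour $k+1$ to $\partial\tau$. It would
yield a simplex with $k+1$ vertices in $\partial\tau$, which is impossible.

\medskip
Let $C_v$ be the cells dual to the vertices of this subdivision, except that
those of the boundary vertices are united into a single cell, a collar of
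$\partial X$. The lemma gives disjoint lifts $\tilde C_v$ of these cells, all
missing $A$. Remove their interiors (including $\Sigma$) from $W$, and identify
points of their frontiers that have the same image. Call the result $W'$.

\st{Proposition 2.2} {\it
\begin{enumerate}
\item[(i)] The induced map $f':W'\to X$ is a covering of degree $\deg f-1$.
The manifold $W'$ is obtained from $W$ by capping off $\Sigma$, if present,
and performing $0$-surgeries away from $A$. Near
$A\cup(\partial W\setminus\Sigma)$ one has $f'=f$.
\item[(ii)] If $X=S^n$, there is a covering $V\to S^n\times I$ with ends $f$ and
$f'\sqcup\id_{S^n}$, whose local degrees are at most the larger of $n+1$ and
the greatest local degree of $f$. When its boundary component $S^n$ is capped
off, $V$ becomes $W\times I$ with $1$-handles attached.
\end{enumerate}}

\pf
Take thin collars on the outer sides of the frontiers of the $\tilde C_v$. In
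$W'$ their inner ends are glued to one another just as the frontiers of the
$C_v$ are glued in $X$. Their union is therefore homeomorphic to the union of
inner collars of the $C_v$, which is $S^n$ with one open ball removed for each
cell. So $W'$ arises from $S^n$ and the capped manifold $W$ by removing equally
many balls from each and identifying the boundary spheres. The two simplices
on any interior $(n-1)$-simplex of $W'$ map to opposite sides of its image, so
$W'$ is oriented and $f'$ is positive. One point has been removed from a
general fibre. This proves (i).

For (ii), remove the sets $\Int\tilde C_v\times(0,1]$ from $W\times[-1,1]$.
What remains is a copy of $W\times I$, whose top contains the disjoint discs
$(\tilde C_v\times0)\cup(\partial\tilde C_v\times[0,1])$. Identify points of
these discs having the same image in $S^n\times[0,1]$. The pieces
$\tilde C_v\times0$ now form a boundary sphere, to which we attach
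$S^n\times[0,1]$. This gives $V$, with its map to $S^n\times[-1,1]$.

As before, collars of the discs fit together to form $S^n\times[0,1]$ with a
notch cut in the top over each cell. So $V$ consists of $W\times I$ and
$S^n\times I$ glued along disjoint discs in their tops, as required. At an
identified point the local degree is at most the number of cells that meet
below it, which is at most $n+1$. Elsewhere it is 1 or a local degree of $f$.

\sect{\S 3 Tame coverings}

Condition $(*)$ requires that few sheets are branched over large simplices.
We now show that this can always be arranged.

\st{Definition 3.1} A positive map of $n$-manifolds is {\bf moderate} if
$\dim\{x:r(x)\geq s\}\leq n-s$ for all $s\geq2$. Let $b(y)$ be the sum of the
local degrees of the branch points over $y$. The map is {\bf tame} if
$\dim\{y:b(y)\geq s\}\leq n-s$ for all $s\geq1$. Only interior points are
considered. A map is tame near $A$ if its restriction to some neighbourhood
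of $A$ is tame.

\medskip
Tame maps are moderate. Below, $X$ is again $S^n$ or $D^n$.

\st{Lemma 3.2} {\it A moderate covering $f:W\to X$ which is tame near a compact
set $A$ can be made tame by a perturbation that is fixed on $\partial W$ and
near $A$. When $W$ is closed, the perturbation is realised by a concordance
with the same local degrees as $f$.}

\pf
If $X=S^n$, first remove a small ball off the branch set, together with its
inverse image. So we may take $X$ to be a convex cell. Triangulate, with a
subcomplex $N$ that is a neighbourhood of $A$ on which $f$ is tame. Move the
images of the barycentres outside $N\cup\partial W$ slightly and generically.
Positivity, local degrees and injectivity on each original simplex persist.

Consider a fibre in which the branch points in $N$ contribute $s$ to $b$. The
others lie in distinct open simplices $\zeta_i$, and
$\codim\zeta_i\geq r(\zeta_i)$. By Lemma 1.5 such fibres occur in codimension
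at least $s+\sum r(\zeta_i)$, so the map is tame. The concordance is the
corresponding small simplexwise linear perturbation of $f\times\id$.

\medskip
We use the following theorem of Edmonds \cite{E}: {\it if $Y$ is a closed
connected $m$-manifold, $m\geq3$, then a covering $Y\to S^m$ of degree at
least $3$ extends to a covering of $S^m\times I$ by $Y\times I$ with any given
$2$-handle attached.}

\st{Proposition 3.3} {\it A covering $f:W\to X$ which is tame near a compact
set $A$ agrees on $\partial W$ and near $A$ with a tame covering of the same
degree. When $W$ is closed the two can be taken to be concordant.}

\pf
By Lemma 3.2 it is enough to make $f$ moderate by ball moves away from $A$.
Call an interior open simplex {\it bad} if its local degree is at least 2 and
exceeds its codimension. We prove by induction on $c$, for all $n$ at once,
that bad simplices of codimension at most $c$ can be removed by such moves,
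without increasing the greatest local degree. There are none for $c\leq1$.

Suppose that there are no bad simplices of codimension less than $c$. Let
$N>c$ be the greatest local degree in codimension $c$, attained on $\zeta$.
The map of links is a moderate covering $p:S^{c-1}\to S^{c-1}$ of degree $N$.
We claim that $p$ extends to a covering $D^c\to D^c$ with all local degrees
less than $N$.

For $c=2$ use $N-1$ simple branch points. For $c\geq3$ we may assume by
Lemma 3.2 that $p$ is tame. If $c=3$, then $p$ is a simple covering. By the
L\"uroth--Clebsch theorem (see \cite{BE2}), simple coverings $S^2\to S^2$ of
the same degree are equivalent under homeomorphisms. Hence $p$ is the boundary
of the covering $D^3\to D^3$ branched over $N-1$ parallel arcs with monodromies
$(1\,2),\ldots,(N-1\;N)$.

If $c\geq4$, a $k$-simplex has at least $N-(c-1-k)>k$ unbranched lifts, so
$(*)$ holds. Proposition 2.2(ii) gives a cobordism from $p$ to $p'\sqcup\id$
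with local degrees at most $c$. Attach 2-handles cancelling its 1-handles and
extend $p'$ over them by Edmonds' theorem, carrying the identity sheet along
as a product. Finally cone off the two resulting spheres. The total space is
a ball, and in these last steps no local degree exceeds $\deg p'=N-1$. This
proves the claim.

By induction we may also assume that the extension has no bad simplices of
codimension less than $c$. The star of $\zeta$ is the join
$\partial\zeta*D^c$, and on it we replace $f$ by the join of $f|\partial\zeta$
with the extension. This is a ball move. Inside the star the local degrees,
and the codimensions in which they occur, are those of the extension. On its
frontier they are unchanged, as one sees by counting inverse images of nearby
points outside the image of the star.

Take the triangulation fine, with the closure of $\{r\geq N\}$ full. The stars
of the simplices $\zeta$ in question then miss $A$ and have disjoint interiors,
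so all of them can be treated together. This lowers $N$, and we repeat until
$N\leq c$.

\sect{\S 4 Coverings with a prescribed germ}

We need to undo the 0-surgeries of Proposition 2.2 while keeping a germ fixed.
The next lemma serves as a relative form of Edmonds' theorem.

\st{Lemma 4.1} {\it Let $f:W\to D^n$ be a tame covering of degree at least $3$,
with $W$ connected and $n\geq4$, and let $\dim A\leq n-3$. Every loop in $W$ is
freely homotopic to the core of a symmetric embedding
$S^1\times D^{n-1}\to\Int W\setminus A$.}

\pf
Let $B$ be the branch set and $B_0$ the union of its open $(n-2)$-simplices.
Over a point of $B_0$ there is just one branch point, of local degree 2. Fix an
interior point $y\notin B$. Let $\Omega$ be its inverse image in the universal
cover of $W$, and colour each element of $\Omega$ by its image in $f^{-1}(y)$.

Join distinct $u,v\in\Omega$ by an edge if there is a path from $y$ to $B_0$,
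otherwise missing $B$, whose lifts starting at $u$ and $v$ end at the same
point. Then $u,v$ have different colours. The meridian loop defined by this
path interchanges $u,v$ and fixes every element of any other colour. The graph
is invariant under monodromy. It is connected, because the monodromy is
transitive and meridian loops generate $\pi_1(\Int D^n\setminus B,y)$.

If $uv$ and $vw$ are edges and the three colours are distinct, then the
meridian of $vw$ carries $uv$ to an edge $uw$. We deduce that any $u,v$ of
different colours are adjacent. A shortest path between them can use only
their two colours. Consider the component containing this path of the subgraph
on these colours. Some vertex $w$ of a third colour is adjacent to one of its
vertices, and hence to all of them. The edges $uw$ and $wv$ now give $uv$.

Fix such $u,v$ and let $\gamma$ be a deck transformation. Paths defining the
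edges from $u$ to $v$ and from $u$ to $\gamma v$ combine to give a path
$\alpha$ with both ends in $B_0$. By general position $\alpha$ is an embedded
arc missing $f(A)$. Its two lifts to $W$ through the colours of $u$ and $v$
form a circle representing $\gamma^{\pm1}$. A regular neighbourhood of
$\alpha$ is a ball meeting $B$ in two parallel $(n-2)$-discs. The component
of its inverse image containing the circle is the double covering branched
over these discs, and this is the required embedding.

\st{Proposition 4.2} {\it Let $W$ be a connected $n$-manifold, $n\geq2$, and
$A\subset W$ a polyhedron with $\dim A\leq n-3$. Let $h:W\to D^n$ be a map of
degree $d$ with $h^{-1}(\partial D^n)=\partial W$. Suppose that $h$ is positive
near $\partial W\cup A$, tame near $A$ and at most $a$-to-one on $A$, where
$d\geq n+a$. Then, after $0$-surgeries on $\Int W\setminus A$, there is a
covering of $D^n$ which agrees with $h$ near $\partial W\cup A$. If $n\geq4$,
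no surgeries are needed.}

\pf
It is enough to obtain agreement on $\partial W$ and near $A$, since we can
apply that to the part over a slightly smaller disc. Lemma 1.2 gives a covering
$W_s\to D^n$ of degree $d+s$. If $s>0$, make it tame by Proposition 3.3. An
interior $k$-simplex then has at least
$$d+s-(n-k)-a\geq k+1$$
free lifts. Proposition 2.2(i), with $\Sigma$ one of the new boundary spheres,
reduces $s$ by one at the cost of 0-surgeries. Repeating this proves the first
statement.

The manifold obtained is the connected sum of $W$, away from $A$, with copies of
$S^1\times S^{n-1}$. Suppose $n\geq4$ and make the covering tame again. By
Lemma 4.1 there is a symmetric circle homotopic to the circle factor of one of
these summands. Since $\codim A\geq3$ and $n\geq4$, the two circles are isotopic
in $\Int W\setminus A$. Surgery on the symmetric circle therefore removes the
summand, whatever the framing. By Example 1.3 the covering extends over the
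surgered manifold. We remove all the summands in this way.

\st{Corollary 4.3} {\it A closed connected $n$-manifold, $n\geq4$, is a covering
of $S^n$ of every degree $d\geq n$.}

\pf
Remove an open ball, choose a covering $S^{n-1}\to S^{n-1}$ of degree $d$ on the
boundary, apply Proposition 4.2 with $A$ empty, and cone off.

\sect{\S 5 Extension over handles}

In the next result the degree is restricted only by the index of the handle,
and may be much smaller than the dimension.

\st{Proposition 5.1} {\it Let $Y$ be a closed connected $m$-manifold and
$f:Y\to S^m$ a covering of degree $d$. Suppose that $2\leq j\leq m-4$, $3j<2m$
and $d\geq j+7$. Then $f$ extends to a covering of $S^m\times I$ by
$Y\times I$ with any given $j$-handle attached.}

\pf
By Example 1.3 it is enough to change $f$ by a concordance, and the attaching
map $e$ by an isotopy, so that $e$ becomes symmetric. By Proposition 3.3 we may
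assume that $f$ is tame.

\medskip\noindent{\it Step 1: a model of large degree.}
Let $S_1$ be the core sphere of $e$, let $S_0$ be a parallel sphere outside the
image of $e$, and let $K\cong S^{j-1}\times I$ be the annulus between them. By
Lemma 1.2 and Proposition 3.3 there is a tame covering $G:Y\to S^m$, of some
degree, which equals $f$ near $S_0$ and for which $e$ is symmetric. Here we
choose the ball $\beta$ of Example 1.3 disjoint from $f(S_0)$. Identify a ball
containing $G(K)$ in its interior with a convex cell in $\mathbb R^m$, and
triangulate so that $G$ is simplicial.

We first arrange that, for every open simplex $\rho$ of $Y$,
\begin{equation}
\dim(K\cap\rho)\leq j-\codim\rho. \label{sparse}
\end{equation}
The set $G(S_1)$ is a $(j-1)$-disc whose boundary lies in the branch set of the
double covering of $\beta$, a submanifold of codimension two. By an isotopy
preserving that submanifold, put the boundary in general position within it,
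and the interior in general position in its complement. The lifted isotopy
keeps $e$ symmetric and gives (\ref{sparse}) for $S_1$. Then put the rest of $K$
in general position, keeping $S_1$ fixed.

Next make $K$ generic as in Remark 1.6, except that on $S_1$ we use an
$\iota$-invariant subdivision and move barycentres in pairs, so that $e$ can be
kept symmetric. Triangulate $K$ by the resulting derived subdivision. Then:
\begin{enumerate}
\item[(a)] $G$ is at most 3-to-one on $K$;
\item[(b)] for every simplex $\sigma$ of $K$, the set $G(\sigma)$ lies in the
open star of a simplex $\tau$ of $S^m$, and in an affine $(j+3)$-plane $\Pi$
transverse to the span of $\tau$.
\end{enumerate}
For (a), among four points of $K$ in a fibre there are three of which at most
one is in $S_1$. The proof of Lemma 1.5 applies to these three. By
(\ref{sparse}), over a simplex of codimension $c$ such triples occur in
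dimension at most $(m-c)-3(m-j)<0$.

For (b), the vertices $v_0,\ldots,v_t$ of $\sigma$ lie in open simplices
$\rho_0,\ldots,\rho_t$ of $Y$, each a face of the next or equal to it. By
(\ref{sparse}), $\codim\rho_i\leq j-i$. Since $v_i$ is generic in $\rho_i$,
adjoining it enlarges the span of $\rho_0,v_1,\ldots,v_{i-1}$, unless this is
already the span of $\rho_i$. By induction the span of $\rho_0$ and $\sigma$ has
codimension at most $j-t$. So we can take $\tau=G(\rho_0)$ and enlarge the span
of $G(\sigma)$ to a transverse $j$-plane, and then to $\Pi$.

Property (b) passes to subdivisions of $K$. We may therefore assume that there
are subcomplexes $S_0=K_0\subset K_1\subset\ldots\subset K_l=K$, each obtained
from the previous one by an elementary simplicial expansion.

We shall construct coverings $f_i$ concordant to $f$, and embeddings $\phi_i$
of neighbourhoods of $K_i$ in $Y$, isotopic to the inclusions, such that
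$$f_i\phi_i=G.$$
Start with $f_0=f$ and the inclusion. At the end, $\phi_le$ restricted to a
thin tube is symmetric for $f_l$, and this will complete the proof.

\medskip\noindent{\it Step 2: passing to a slice.}
Let $K_{i+1}=K_i\cup\sigma$, and take $\tau,\Pi$ from (b). Embed a product of
discs $\Delta\times E$ in $S^m$, where $\dim\Delta=j+3$ and $\dim E=m-j-3$, so
that $G(\sigma)\subset\Int\Delta\times0$ and near $G(\sigma)$ the discs
$\Delta\times t$ are parallel to $\Pi$. Choose a connected graph, disjoint from
$G(\sigma)$, which lies in the complement of the branch set of $f_i$ and
generates its fundamental group. As graphs unknot in these dimensions, we may
also require $\Int\Delta\times0$ to contain this graph. Then
$f_i^{-1}(\Delta\times t)$ is connected for generic $t$ near 0.

Let $\lambda$ be a function with compact support in the open star of $\tau$,
equal to 1 near $G(\sigma)$. For a small vector $u$ parallel to $\tau$, the
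homeomorphism $\omega(y)=y+\lambda(y)u$ preserves every simplex. It therefore
lifts to a small homeomorphism $\tilde\omega$ of $Y$ with
$G\tilde\omega=\omega G$. By transversality we can choose $u$ so that
$\omega G(\sigma)$ lies in a fibre $\Delta\times t$ which is generic in the
sense of Remark 1.4. Here the remark is applied to the two copies of $Y$, glued
by $\phi_i$ along a compact neighbourhood of $K_i$ and mapped by $G$ and $f_i$.

Replace $f_i,\phi_i$ by $\omega^{-1}f_i,\phi_i\tilde\omega$, move
$\Delta\times E$ by $\omega^{-1}$, and shrink $E$ to a small disc centred at
$t$. Over $\Delta\times E$ the maps $f_i$, $G$ and $\phi_i$ are now the products
of $\id_E$ with
$$p:P\to\Delta,\qquad g:Q\to\Delta,\qquad\varphi.$$
Here $p,g$ are coverings of $(j+3)$-manifolds, $P$ is connected and
$\sigma\subset\Int Q$. The map $g$ is tame, being a generic fibre of the tame
map $G$. The map $\varphi$ embeds a neighbourhood in $Q$ of $A=K_i\cap Q$ into
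$P$, and $p\varphi=g$.

\medskip\noindent{\it Step 3: changing the covering in the slice.}
The part of $\sigma$ outside the interior of the domain of $\varphi$ lies in a
smaller simplex, disjoint from $A$, which stands on the free face of $\sigma$.
Collapsing across this simplex is realised by an isotopy of $Q$ supported near
it. Composing with $\varphi$, we obtain an embedding $\psi$ of a neighbourhood
of $A\cup\sigma$ into $P$ which equals $\varphi$ near $A$.

The polyhedron $\psi(A\cup\sigma)$ has dimension at most $j$. The map
$g\psi^{-1}$ is tame near it and, by (a), at most 3-to-one on it. So
Proposition 4.2 gives a covering $p':P\to\Delta$ equal to $p$ near $\partial P$
and to $g\psi^{-1}$ near $\psi(A\cup\sigma)$. In particular $p'=p$ near
$\psi(A)$. Since $d\geq(j+4)+3$, a second application gives a covering
$$H:P\times I\to\Delta\times I$$
with ends $p,p'$, equal to $p\times\id$ near $(\partial P\cup\psi(A))\times I$.

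Write $E=(\partial E\times I)\cup E'$, with $E'$ a smaller disc. Define
$f_{i+1}$ to be $p'\times\id$ on $P\times E'$, to be $H\times\id_{\partial E}$
over the collar, and to be $f_i$ outside $P\times E$. This is a covering. It is
concordant to $f_i$ by the same formula, with $E$ replaced by $E\times I$ and
the collar by a collar of $(E\times0)\cup(\partial E\times I)$.

We may take $E$ so small that $f_{i+1}=f_i$ near $\phi_i(K_i)$. Let
$\phi_{i+1}$ be $\phi_i$ near $K_i$ and $\psi\times\id$ near $\sigma$. It is a
local homeomorphism and is injective on $K_{i+1}$, so it embeds a neighbourhood.
It is isotopic to the inclusion because $K_{i+1}$ collapses to $K_i$. Finally
$f_{i+1}\phi_{i+1}=G$, as required.

\medskip
We recall Wall's theorem \cite{W1}: {\it if $W$ is a connected cobordism of
dimension $k$ on $Y'$, and $(W,Y')$ is $r$-connected with $r\leq k-4$, then $W$
has a handle decomposition on $Y'$ with no handles of index at most $r$.}

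\st{Corollary 5.2} {\it Let $W$ be a connected cobordism of dimension $k\geq10$
between non-empty closed manifolds $Y$ and $Y'$, and suppose that $(W,Y')$ is
$(\lfloor k/2\rfloor-1)$-connected. Then every covering $Y\to S^{k-1}$ of degree
at least $\lceil k/2\rceil+7$ extends to a covering $W\to S^{k-1}\times I$.}

\pf
By Wall's theorem $W$ is built on $Y$ with handles of index at most
$\lceil k/2\rceil$, and the 0-handles can be cancelled. Attach the 1-handles
first, beginning with those that join different components. Each can be
attached along two lifts of a small ball off the branch set, that is,
symmetrically. From then on the level manifold is connected, and
Proposition 5.1 applies to every remaining handle.

\sect{\S 6 The least degree of a covering}

A {\bf framing} is a stable trivialisation of the tangent microbundle. By
framed surgery in its interior, a framed $k$-manifold can be made
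$(\lfloor k/2\rfloor-1)$-connected (\cite{W2}, Chapter 1). Put
$$\theta(k)=\min\bigl(k,\;\lceil k/2\rceil+7\bigr).$$

\st{Lemma 6.1} {\it Let $P$ be a framed $k$-manifold and
$p:(P,\partial P)\to(D^k,\partial D^k)$ a map of degree $d\geq\theta(k)$ which
is a covering on the boundary. Then $P$ is framed cobordant, relative to its
boundary, to a manifold $P'$ over which $p|\partial P$ extends to a covering of
$D^k$ of degree $d$.}

\pf
For $k=0$ cancel points of opposite sign. For $k=1$, $P$ consists of $d\geq1$
arcs running from one end of $D^1$ to the other, together with circles, which
we absorb into an arc by 0-surgeries. For $2\leq k\leq d$, make $P$ connected
and apply Proposition 4.2 with $A$ empty; all the 0-surgeries can be framed.

Otherwise $k>d\geq\lceil k/2\rceil+7$, and so $k\geq16$. Take $P'$ to be
$(\lfloor k/2\rfloor-1)$-connected, apply Corollary 5.2 to the complement of an
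open ball in $P'$, and cone off.

\medskip
A polyhedron $K$ in a closed connected $n$-manifold $M$ is a {\bf spine} if the
closed complement of a regular neighbourhood of $K$ is a ball. Given a positive
map $g$ from a neighbourhood of $K$ to $S^n$, let $\mu(y)$ be the sum of the
local degrees of $g$ at the points of $K$ over $y$. If $g$ is simplicial and $K$
is a subcomplex, then $\mu$ is constant on open simplices.

\st{Theorem 6.2} {\it Let $n\geq4$ and $d\geq\lfloor n/2\rfloor+8$. Suppose
that $K$, $g$ and the triangulations can be chosen so that, for every $k$,
$$\mu\leq d-\theta(k)\quad\mbox{on every open $k$-simplex of $S^n$.}$$
Then $M$ is a covering of $S^n$ of degree $d$.}

\pf
For $n\leq16$ this follows from Corollary 4.3, so let $n\geq17$. Extend the
germ of $g$ along $K$ to a map $F:M\to S^n$ of degree $d$, and frame the open
ball $M\setminus K$. We shall alter the manifold and the map, by framed
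cobordisms supported away from $K$, so that $F$ becomes positive over
neighbourhoods of the successive skeleta. The cobordisms are extended from
inverse images in the manner usual in surgery theory \cite{Br}.

Suppose that $F$ is positive over a neighbourhood of the $(k-1)$-skeleton, and
let $\tau$ be an open $k$-simplex. Choose a disc $\Delta\subset\tau$ so large
that $\tau\setminus\Int\Delta$ lies in that neighbourhood. Near $K$ the map is
still $g$, which is simplicial and non-degenerate. Over a thin neighbourhood of
$\Delta$, the inverse image therefore splits into two disjoint parts. The first
is a neighbourhood of the lifts of $\Delta$ in $K$; there $F$ is positive of
degree $\mu$, and we leave it alone. The second part misses $K$, so it is
framed, and it has degree $d-\mu$.

On the second part compose $F$ with a small homeomorphism of $S^n$, supported
near $\Delta$, that carries a generic parallel copy of $\Delta$ to $\Delta$. By
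Remark 1.4 we may then assume that this part is a product
$$p\times\id:P\times E\to\Delta\times E,\qquad\dim E=n-k,$$
with $p$ positive over a neighbourhood of $\partial\Delta$. The $k$-manifold
$P$ inherits a framing, and $\deg p=d-\mu\geq\theta(k)$. Lemma 6.1 gives a
covering $p':P'\to\Delta$ and a framed manifold $Z$ with boundary
$P\cup_{\partial P}P'$. Extend $p\cup p'$ to a map $Z\to\Delta$.

Attach $Z\times E$ along $P\times E$ to the top of the product cobordism on our
manifold. The effect is to replace $P\times E$ by
$$(Z\times\partial E)\cup(P'\times E).$$
The first piece maps to $\Delta\times\partial E$, which misses the $k$-skeleton,
and the second is mapped positively. So the new map is positive over a
neighbourhood of $\tau$. It remains positive over a neighbourhood of the
simplices already treated, and it still has degree $d$.

After treating all simplices we have a covering $M'\to S^n$ of degree $d$.
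Nothing has changed on a small regular neighbourhood $U$ of $K$. Write
$M=U\cup V$ and $M'=U\cup V'$, where $V$ is a ball. The construction provides a
framed cobordism $Z'$ from $V$ to $V'$ relative to $\partial U$, and by surgery
we may take $Z'$ to be $(\lfloor(n+1)/2\rfloor-1)$-connected. Then
$W=(U\times I)\cup Z'$ is a cobordism from $M'$ to $M$, and $(W,M)$ has the same
connectivity as $Z'$, since $V$ is contractible. Now
$$\lceil(n+1)/2\rceil+7=\lfloor n/2\rfloor+8\leq d,$$
so by Corollary 5.2 the covering extends over $W$. Its restriction to $M$ is
the required covering.

\st{Theorem 6.3} {\it Let $M$ be a closed, simply connected PL $n$-manifold,
$n\geq4$.
\begin{enumerate}
\item[(i)] If $M$ is almost parallelisable, then it is a branched covering of
$S^n$ of every degree $d\geq\lfloor n/2\rfloor+8$.
\item[(ii)] If $M$ is $q$-connected, $q\geq1$, then it is a branched covering of
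$S^n$ of every degree $d\geq\max(n-q-1,\;\lfloor n/2\rfloor+8)$. In particular
$\delta(M)\leq n-2$ whenever $n\geq19$.
\end{enumerate}}

\pf
By Corollary 4.3 we may assume $n\geq17$. In (i) put $q=1$. In (ii) we may
assume $q\leq n/2$, since larger values give the same bound. By Wall's theorem,
the complement of an open ball in $M$ has a handle decomposition with indices
at most $n-q-1$. So $M$ has a spine $K$ of codimension at least $q+1$.

In case (i), a parallelisable open $n$-manifold immerses in $\mathbb R^n$
\cite{HP}; let $g$ be an orientation-preserving immersion of a neighbourhood of
$K$. In case (ii), let $g:M\to S^n$ be a tame covering of any degree, which
exists by Lemma 1.2 and Proposition 3.3. In both cases $g$ is tame.

Make $g$ simplicial, put $K$ in general position with respect to the simplices,
and make it generic. Within an open simplex $\tau$ of $S^n$, the points having
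$\ell$ inverse images in $K$ then form a set of codimension at least
$\ell(q+1)$. Also $\codim\tau\geq b$, by tameness. Subdivide so that $K$ is a
subcomplex and $g$ is again simplicial. On an open $k$-simplex with $\ell$
lifts in $K$ we obtain
$$b+\ell(q+1)\leq n-k.$$

If none of these lifts is branched, as always happens in case (i), then
$\mu=\ell\leq\lfloor(n-k)/2\rfloor$, and so
$$d-\mu\geq\lfloor k/2\rfloor+8\geq\theta(k).$$
If one of them is branched, then $\mu\leq b+\ell-1\leq n-k-q-1$, and in case
(ii) this gives $d-\mu\geq k\geq\theta(k)$. Theorem 6.2 now applies.

\st{Corollary 6.4} {\it For $n\geq4$, the greatest value of $\delta(M)$ among
closed, simply connected, almost parallelisable $n$-manifolds lies between
$\lfloor n/2\rfloor$ and $\lfloor n/2\rfloor+8$.}

\pf
By Theorem 2.5 of \cite{BE1}, $\delta(M)$ is at least the rational cup length
of $M$. The manifolds $(S^2)^{n/2}$ for $n$ even and $(S^2)^{(n-3)/2}\times S^3$
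for $n$ odd belong to the class and have cup length $\lfloor n/2\rfloor$. The
upper bound is Theorem 6.3(i).

\st{Example 6.5} Stably parallelisable manifolds are almost parallelisable, so
Theorem 6.3(i) applies to compact simply connected Lie groups and to simply
connected closed smooth hypersurfaces of $\mathbb R^{n+1}$. It also applies to
the flag manifold $G/T$ of a compact connected Lie group. This is K\"ahler, so
its cup length is half its dimension $n$, and therefore
$$n/2\leq\delta(G/T)\leq n/2+8.$$

\st{Remark 6.6} Almost parallelisability was used only to find the immersion
$g$. The same count would give $\lfloor n/2\rfloor+8$ for any simply connected
manifold admitting, near a spine of codimension two, a positive map with local
degree at most $c/2+1$ in each codimension $c$. Proposition 3.3 gives only
local degree at most $c$, and we do not know whether the stronger condition
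can always be met.

\end{document}
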